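\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,textwidth=6.5in,textheight=9in,hcentering]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathscr D}
\newcommand{\HH}{\mathcal H}
\newcommand{\W}{\mathcal W}
\newcommand{\A}{\mathcal A}
\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\setlist[enumerate,1]{label=\textup{(\roman*)},leftmargin=2.6em}

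\title[A converse to the entropy obstruction]{A converse to the entropy obstruction for frames of self-affine measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\mu$ be the equal-weight self-affine measure of a real expanding matrix $M$ and a set $\D\subset\R^d$ of $N$ digits. Wang and Tang showed that $\mu$ can have a frame measure only if its coding has zero conditional entropy. We add a second necessary condition, on the vanishing character sums of $\D$. For every $\D$ and almost every $M$, we prove that the two conditions together are equivalent to the existence of a Fourier frame. No separation is assumed. In particular, for almost every pair $(M,\D)$, a Fourier frame exists if and only if $N<|\det M|$. We also show that a Bernoulli convolution with rational ratio $\rho\le1/2$ has a Fourier frame unless $1/\rho$ is an odd integer, and that singular measures with Fourier frames occur when $N=|\det M|$. An example shows that the exceptional set of matrices cannot be removed.
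\end{abstract}
\maketitle

\section{Introduction}

Put $e_\lambda(x)=\ee^{2\pi i\langle\lambda,x\rangle}$. Following Dutkay, Han and Weber \cite{DHW}, we call a positive Borel measure $\Gamma$ a \emph{frame measure} for a compactly supported probability measure $\mu$ on $\R^d$ if, for some $0<A\le C<\infty$,
\begin{equation}\label{eq:frame}
A\|f\|^2\le\int|\langle f,e_\lambda\rangle|^2\,d\Gamma(\lambda)\le C\|f\|^2
\qquad(f\in L^2(\mu)).
\end{equation}
We say that $\mu$ has a \emph{Fourier frame} if $\Gamma$ can be taken to be a counting measure. It is \emph{spectral} if $L^2(\mu)$ has an orthonormal basis of exponentials.

For singular self-affine measures, the main source of Fourier frames has been spectrality, from Jorgensen and Pedersen \cite{JP} to the theorem on Hadamard triples \cite{DHLai}. Lai and Wang \cite{LaiWang} found nonspectral examples among Moran measures, whose scaling changes from level to level. Recent progress has been in the negative direction. De Dios Pont, Liehr and Taylor \cite{PLT} and Fu, Song and Wang \cite{FSW} proved that the middle-third Cantor measure has no Fourier frame. Further arithmetic obstructions appear in \cite{FW,WT1}.

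Let $M$ be a real $d\times d$ matrix whose eigenvalues all have modulus greater than one. Let $\D=\{d_0,\dots,d_{N-1}\}\subset\R^d$ have $N\ge2$ elements. We study the law $\mu=\mu_{M,\D}$ of
\[
X=\sum_{j\ge1}M^{-j}d_{\omega_j},
\]
where the $\omega_j$ are independent and uniform on $D_N=\{0,\dots,N-1\}$. Write $H=H(\omega_1\mid X)$ for the conditional entropy of the first symbol. Wang and Tang \cite[Theorem~1.1 and Proposition~2.4]{WT2}, extending \cite{WT1,Wang}, proved that
\begin{equation}\label{eq:WT}
\mu\text{ has a frame measure}\ \Longrightarrow\ H=0\ \Longrightarrow\ N\le|\det M|.
\end{equation}
We strengthen the first implication, and then show that the strengthened statement has a converse for almost every $M$.

By a \emph{character} we mean a homomorphism from $\R^d$ to the unit circle, not necessarily continuous. Call a finite set $E\subset\R^d$ \emph{zero-determined} if the restrictions to $E$ of the characters $\chi$ with $\sum_{x\in E}\chi(x)=0$ span all functions on $E$ with sum zero. Equivalently, only the constants are orthogonal to all these restrictions. The set $\D$ is zero-determined if $\D=D_N$, or if the vectors $d_k-d_0$, $k\ge1$, are rationally independent. In both cases there are characters with $\chi(d_k-d_0)=\ee^{2\pi ijk/N}$ for each $j$. The set $\{0,1,3\}$ is not zero-determined, since $1+z+z^3$ has no unimodular root. Put $\D_n=\D+M\D+\dots+M^{n-1}\D$.

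\begin{theorem}\label{thm:necessary}
If $\mu_{M,\D}$ has a frame measure, then $H=0$ and $\D_n$ is zero-determined for every $n\ge1$.
\end{theorem}

The second conclusion contains the arithmetic obstructions just mentioned; see Example~\ref{ex:known}. Our main result is the following classification.

\begin{theorem}\label{thm:main}
Fix $\D\subset\R^d$. For every expanding matrix $M$ outside a Lebesgue null set, the following conditions are equivalent.
\begin{enumerate}
\item $\mu_{M,\D}$ has a Fourier frame.
\item $\mu_{M,\D}$ has a frame measure.
\item $H=0$ and $\D$ is zero-determined.
\item $N<|\det M|$ and $\D$ is zero-determined.
\end{enumerate}
For $d=1$, the exceptional set has Hausdorff dimension zero.
\end{theorem}

The pieces of the attractor may overlap, and no bound on $\|M^{-1}\|$ is imposed. Letting the digits vary, we find that both implications in \eqref{eq:WT} are reversible almost everywhere.

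\begin{corollary}\label{cor:ae}
For almost every pair $(M,\D)$, the measure $\mu_{M,\D}$ has a Fourier frame if and only if $H=0$, and this holds if and only if $N<|\det M|$.
\end{corollary}

The construction also gives explicit examples. Write $\mu_{\rho,N}$ for the measure with $d=1$, $M=1/\rho$ and $\D=D_N$.

\begin{theorem}\label{thm:explicit}
Let $0<\rho<1/N$. Suppose that $\rho$ is transcendental, or that the leading and constant coefficients of its primitive minimal polynomial over $\Z$ both have modulus at least $N$. Then $\mu_{\rho,N}$ has a Fourier frame.

Consequently, for rational $\rho\in(0,1)$, the measure $\mu_{\rho,2}$ has a Fourier frame if and only if $\rho\le1/2$ and $1/\rho$ is not an odd integer.
\end{theorem}

Thus the Cantor measure with ratio $2/5$ has a Fourier frame, although the one with ratio $1/3$ has none. By Dai, He and Lau \cite{DHL}, $\mu_{\rho,N}$ is spectral only when $1/\rho\in N\Z$. We know of no earlier nonspectral Bernoulli convolution with a Fourier frame.

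In the critical case $N=|\det M|$ with integer data, a frame measure exists only when $\mu$ is normalized Lebesgue measure on its attractor \cite[Theorem~1.3]{WT2}. The case of real digits is left open there. The analogous statement turns out to be false.

\begin{theorem}\label{thm:critical}
Let $d=1$, $M=N\ge3$ and $d_0=0$. For a residual set of $(d_1,\dots,d_{N-1})\in\R^{N-1}$, the measure $\mu_{M,\D}$ is singular and has a Fourier frame.
\end{theorem}

One would like the converse of Theorem~\ref{thm:necessary} to hold for every $M$. Example~\ref{ex:unit} disproves this, even for two digits and disjoint pieces.

Section~\ref{sec:prelim} reduces the construction of a frame to finding frequency measures that equidistribute and have a uniform Bessel bound. Section~\ref{sec:necessary} proves Theorem~\ref{thm:necessary}. Section~\ref{sec:count} bounds the multiplicity of overlaps, by a nonconformal version of Shmerkin's $L^q$ theorem \cite{Shmerkin}. Section~\ref{sec:main} combines this bound with a Riesz product to prove Theorem~\ref{thm:main}. The remaining results are in Section~\ref{sec:examples}.

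\section{Preliminaries}\label{sec:prelim}

Outside \eqref{eq:frame} and its applications, $c$ and $C$ denote positive constants that may change. Translating $\D$ affects none of the properties above, so we assume $d_0=0$. Let $K=\supp\mu$, let $G$ be the group generated by $\D$, and put
\[
G_n=G+MG+\dots+M^{n-1}G,\qquad G_\infty=\bigcup_nG_n.
\]
The dual $\widehat{G_n}$ of the discrete group $G_n$ is a torus, and its elements extend to characters of $\R^d$. For a sequence of vectors $z=(z_1,\dots,z_n)$, set
\[
t_z=\sum_{j=1}^nM^{-j}z_j,\qquad b_z=M^nt_z.
\]
A word in $D_N^n$ is read as the corresponding sequence of digits. Then $X=t_{\omega|_n}+M^{-n}X_n$, where $X_n$ has law $\mu$ and is independent of $\omega|_n=(\omega_1,\dots,\omega_n)$.

\subsection{A cone of operators}

Let $\PP$ be the law of $\omega$ and $\HH=L^2(\PP)$. We regard $L^2(\mu)$ as a subspace of $\HH$ through $f\mapsto f(X)$. Splitting off the first $n$ symbols gives $\HH=\HH_n\otimes\HH$, where $\HH_n=L^2(D_N^n)$. On $\HH_n$, let $I_n$ be the identity and $\Pi_n$ the projection onto the constants.

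Write $P[h]f=\langle f,h\rangle h$ and $P_\lambda=P[e_\lambda(X)]$. Let $\mathcal C$ be the cone of finite sums $\sum c_\lambda P_\lambda$ with $c_\lambda\ge0$. Let $\W$ be its weak* closure in the bounded operators on $\HH$. On bounded sets, the weak* topology is the weak operator topology.

\begin{lemma}\label{lem:cone}
Suppose that $T_1,T_2,\ldots\in\W$ are compact and $cI\le\sum_nT_n\le CI$. Then $\mu$ has a Fourier frame.
\end{lemma}

\begin{proof}
The dual of the Banach space of compact operators is the trace class. Hence $T_n$ lies in the weak closure of $\mathcal C$ in that space. Since $\mathcal C$ is convex, $T_n$ lies in its norm closure. Choose $T_n'\in\mathcal C$ with $\|T_n-T_n'\|\le c2^{-n-1}$. Then $\sum T_n'$ lies between $(c/2)I$ and $(C+c/2)I$, so its coefficients define an atomic frame measure for $\mu$.

By Freeman and Speegle \cite[Theorem~1.3]{FS}, every bounded continuous frame can be sampled, possibly with repetitions, to give a frame. A unit vector occurs in a frame at most as many times as the upper frame bound. Deleting repetitions therefore leaves a Fourier frame.
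\end{proof}

Given finite positive measures $\gamma_k$ on $\R^d$, put
\[
\A_k(g)=\int e_\lambda(g)P_\lambda\,d\gamma_k(\lambda).
\]
The Cauchy--Schwarz inequality gives $\|\A_k(g)\|\le\|\A_k(0)\|$. We call $(\gamma_k)$ an \emph{averaging sequence} if
\begin{equation}\label{eq:avg}
\sup_k\|\A_k(0)\|<\infty,\qquad
\inf_k\langle\A_k(0)1,1\rangle>0,\qquad
\A_k(g)\to0\text{ weakly for }g\in G_\infty\setminus\{0\}.
\end{equation}
For $\chi\in\widehat{G_n}$, define $v_\chi\in\HH_n$ by $v_\chi(u)=\chi(b_u)$.

\begin{lemma}\label{lem:avg}
Suppose that an averaging sequence exists. Let $T$ be an operator on $\HH_n$. Assume that, for every $m\ge1$, we have $T\otimes\Pi_m=\int P[v_\chi]\,d\theta_m(\chi)$ for a finite positive measure $\theta_m$ on $\widehat{G_{n+m}}$. Then $T\otimes P_0\in\W$.
\end{lemma}

\begin{proof}
Pass to a subsequence along which $\A_k(0)$ has a weak limit $\A$. Put $l=n+m$, and let $\chi_\lambda$ be the restriction of $e_\lambda$ to $G_l$. Since $e_\lambda(M^lX)=e_\lambda(b_{\omega|_l})e_\lambda(X_l)$, we have $P[v_{\chi_\lambda}]\otimes P_\lambda\in\mathcal C$. Thus, for every trigonometric polynomial $Q\ge0$ on $\widehat{G_l}$,
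\[
\int Q(\chi_\lambda)\,P[v_{\chi_\lambda}]\otimes P_\lambda\,d\gamma_k(\lambda)\in\W.
\]
The entries of the matrix $Q(\chi)P[v_\chi]$ are trigonometric polynomials with frequencies in $G_l$. By \eqref{eq:avg}, only their constant terms survive as $k\to\infty$. Hence $(\int QP[v_\chi]\,d\chi)\otimes\A\in\W$, where $d\chi$ is Haar measure.

Taking for $Q$ the Fej\'er means of $\theta_m$ gives $T\otimes\Pi_m\otimes\A\in\W$. Testing on functions of finitely many symbols shows that $\Pi_m\otimes\A\to\langle\A1,1\rangle P_0$ weakly as $m\to\infty$. Since $\langle\A1,1\rangle>0$, the lemma follows.
\end{proof}

\subsection{Typical matrices}

We call $M$ \emph{typical} for $\D$ if it satisfies two conditions. The first is:
\begin{enumerate}
\item[(T1)] The eigenvalues are simple, two of them have equal modulus only if they are conjugate, and no nonreal eigenvalue has a real positive-integer power.
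\end{enumerate}
Under (T1), $\R^d$ is a direct sum of invariant lines and planes $E_i$. We choose coordinates in which they are orthogonal and $M$ acts on $E_i\cong\R$ or $\mathbb C$ as multiplication by an eigenvalue $\beta_i$. In particular, $\|M^{-1}\|<1$. Let $\pi_i$ be the projection onto $E_i$. The second condition is:
\begin{enumerate}
\item[(T2)] For each finite $F\subset G$ there are $c,\delta>0$ such that $|\pi_it_\eta|\ge c|\beta_i|^{-n/2}$ for all $i$, all large $n$, and all $\eta\in F^n$ with $\eta_1\ne0$ and at most $\delta n$ nonzero entries.
\end{enumerate}

\begin{lemma}\label{lem:typical}
Almost every expanding matrix is typical for $\D$. For $d=1$, the exceptions have Hausdorff dimension zero.
\end{lemma}

\begin{proof}
Condition (T1) holds almost everywhere, since simple eigenvalues depend submersively on $M$. For $g\ne0$, the polynomial $\det(g,Mg,\dots,M^{d-1}g)$ in $M$ is nonzero. Hence, for almost every $M$, each $\pi_i$ is injective on the countable group $G$.

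These properties and the projections $\pi_i$ are unchanged when $M$ is multiplied by a scalar. By polar coordinates, it suffices to fix $\pi_i$, $F$ and $r<1$, and to show that the numbers $x=1/\beta_i$ with $|x|\le r$ for which (T2) fails form a set of dimension zero.

We have $\pi_it_\eta=xf_\eta(x)$, where $f_\eta(x)=\sum_j\pi_i(\eta_j)x^{j-1}$. These polynomials have bounded coefficients, and $|f_\eta(0)|\ge c$. By Jensen's formula, they have at most $\kappa$ zeros in $|x|<(1+r)/2$, for a fixed $\kappa\ge1$. Divide out these zeros and apply Harnack's inequality. It follows that, for small $\eps$, the set $\{|x|\le r:|f_\eta(x)|<\eps\}$ is covered by $\kappa$ discs of radius $C\eps^{1/\kappa}$.

There are at most $\ee^{h(\delta)n}$ sequences $\eta$ as in (T2), where $h(\delta)\to0$ as $\delta\to0$. For every $\delta$, an exceptional $x$ satisfies $|f_\eta(x)|<r^{n/2-1}$ for one of them, for infinitely many $n$. The exceptional set thus has dimension at most $2\kappa h(\delta)/\log(1/r)$. Let $\delta\to0$.
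\end{proof}

\begin{lemma}\label{lem:sep}
Let $M$ be typical, let $F\subset G_L$ be finite, and form $t_\eta,b_\eta$ with $M^L$ in place of $M$.
\begin{enumerate}
\item There is $c>0$ such that $|\pi_it_\eta|\ge c^k$ for all $i,k$ and all nonzero $\eta\in F^k$. In particular, the sum $G+MG+\cdots$ is direct.
\item Given $g\in G_\infty\setminus\{0\}$ and $R>0$, there is $\delta>0$ such that, for large $k$, every $\eta\in F^k$ with $|M^{Lk}g+b_\eta|\le R$ has at least $\delta k$ nonzero entries.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an expansion $\sum M^lg_l$, $g_l\in G$, of $g$ and of each element of $F$, using the zero expansion for $0$. This turns $\eta$ into a sequence of length $Lk$ in a finite subset of $G$.

For (i), delete its leading zeros, append zeros until its length is a fixed large multiple of $k$, and apply (T2). For (ii), put the coefficients of $g$ in front. If $\eta$ had too few nonzero entries, (T2) would give $|M^{Lk}g+b_\eta|\ge c|\beta_i|^{Lk/2}>R$.
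\end{proof}

\section{The character obstruction}\label{sec:necessary}

The use of dominated convergence against $|\widehat\mu|^2\,d\Gamma$ comes from \cite{PLT,FSW,FW}. Here compactness replaces the explicit mask estimates of those papers.

\begin{proof}[Proof of Theorem~\ref{thm:necessary}]
Let $\Gamma$ satisfy \eqref{eq:frame}. By \eqref{eq:WT}, $H=0$. Hence $\omega_1$, and by induction every $\omega_j$, is a function of $X$. Thus $L^2(\mu)=\HH$ and $\#\D_n=N^n$. Since $\mu=\mu_{M^n,\D_n}$, it is enough to show that $\D$ is zero-determined.

For a function $F$ on $\D$, put $\widehat F(\chi)=N^{-1}\sum_{x\in\D}F(x)\overline{\chi(x)}$, and let $m=\widehat1$. Write $\chi_j=e_\lambda\circ M^{-j}$, so that $\widehat\mu(\lambda)=\prod_jm(\chi_j)$. For a finite set $W\subset\N$, apply the upper frame bound to the indicator of an event that prescribes the symbols in $W$. This gives
\begin{equation}\label{eq:window}
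\int\prod_{j\notin W}|m(\chi_j)|^2\,d\Gamma(\lambda)\le CN^{\#W}.
\end{equation}

Suppose that $\D$ is not zero-determined. Then there is $F$, of mean zero and mean square one, such that $\widehat F$ vanishes wherever $m$ does. By compactness of $\widehat G$, for each $\eps>0$ there is $C_\eps$ with
\[
|\widehat F|^2\le\eps+C_\eps|\widehat F|^2|m|^2.
\]
The lower frame bound for $F(d_{\omega_n})$, together with \eqref{eq:window}, yields
\[
A\le\int|\widehat F(\chi_n)|^2\prod_{j\ne n}|m(\chi_j)|^2\,d\Gamma
\le\eps CN+C_\eps\int|\widehat F(\chi_n)|^2|\widehat\mu|^2\,d\Gamma.
\]
The measure $|\widehat\mu|^2d\Gamma$ is finite, and $\widehat F(\chi_n)\to0$ boundedly for every $\lambda$. Letting $n\to\infty$ and then $\eps\to0$ gives $A\le0$, a contradiction.
\end{proof}

\begin{example}\label{ex:known}
Let $\D=D_N$ and $M=\beta>N$. Suppose that $\beta^k=a/b$ in lowest terms, with $b\mid N$ and $N/b\nmid a$. This is the case excluded in \cite{WT1}, and it includes those of \cite{PLT,FSW,FW}.

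The character sum of $\D_{k+1}$ is $\prod_{j=0}^kp(\chi(\beta^j))$, where $p(z)=1+\dots+z^{N-1}$. Put $\zeta=\ee^{2\pi ib/N}$. If $\chi(1)=\zeta$, then $\chi(\beta^k)^b=\zeta^a\ne1$ and $\chi(\beta^k)^N=1$, so the last factor vanishes. Dividing the first factor by $\chi(1)-\zeta$ therefore leaves the zero set unchanged. The result is the character sum of a nonconstant function on $\D_{k+1}$, so $\D_{k+1}$ is not zero-determined.
\end{example}

\section{The multiplicity of overlaps}\label{sec:count}

This section does not involve frames. Its purpose is the following estimate.

\begin{theorem}\label{thm:count}
Let $M$ be expanding and satisfy \textup{(T1)}. Let $\Sigma\subset\R^d$ be finite, and suppose that, for some $c_0>0$,
\begin{equation}\label{eq:expsep}
|\pi_i(t_u-t_v)|\ge c_0^k\qquad\text{for all $i,k$ and all distinct }u,v\in\Sigma^k.
\end{equation}
If $w:\Sigma\to(0,1]$ satisfies $\sum w\le|\det M|$, then, for every $R>0$,
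\[
\sup_{x\in\R^d}\ \sum_{u\in\Sigma^k,\ |b_u-x|\le R}w(u_1)\cdots w(u_k)\le\ee^{o(k)}.
\]
\end{theorem}

For $d=1$ this follows from Shmerkin \cite{Shmerkin}, and similarities of $\R^d$ are treated by Corso and Shmerkin \cite{CS}. We follow their plan of proving that convolution flattens $L^q$ norms and then using \eqref{eq:expsep}. The smoothing effect of repeated self-convolution is an idea of Hochman \cite{Hochman}. Nonconformal scales were used for entropy by Rapaport \cite{Rapaport}. In place of an inverse theorem, we use the elementary inequality \eqref{eq:amplify}.

\subsection{Moments modulo a subspace}

Fix $q\ge2$, and put $p=w/\sum w$ and $\varrho=\|M^{-1}\|<1$. Let $\nu$ be the law of $\sum_{j\ge1}M^{-j}z_j$, where the $z_j$ are independent with law $p$. Let $\nu_n$ be the law of the $n$th partial sum. Thus $\nu=\nu_n*M^{-n}\nu$, where matrices act on measures by pushforward.

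For a subspace $V\subset\R^d$, put $V_n=M^nV$. Let $J_n(V)\ge1$ be the factor by which $M^n$ expands volume on $V$. Let $\Lambda_ny$ be the orthogonal projection of $M^ny$ onto $V_n^\perp$, and set $|y|_n=|\Lambda_ny|$. These seminorms satisfy
\[
|y|_n\le\varrho|y|_{n+1},\qquad |y|_{n+1}\le\|M\|\,|y|_n.
\]
For a finite positive measure $\theta$, define
\[
Z_n^V(\theta)=J_n(V)^{1-q}\int_{V_n^\perp}\theta\{y:|\Lambda_ny-x|\le1\}^q\,dx.
\]
For a random vector, $Z_n^V$ refers to its law. The functional $(Z_n^V)^{1/q}$ is monotone, homogeneous, convex and translation invariant. An \emph{$n$-cell} is the preimage under $\Lambda_n$ of a cube in a fixed grid of side $d^{-1/2}$ in $V_n^\perp$.

\begin{lemma}\label{lem:Z}
The following hold with constants independent of $V,n,m$.
\begin{enumerate}
\item If $|Y-Y'|_n\le R$, then $Z_n^V(Y)\le C_RZ_n^V(Y')$. Also, $J_n(V)^{1-q}\sum_Q\theta(Q)^q\le CZ_n^V(\theta)$, where $Q$ runs over the $n$-cells.
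\item If each $\theta_Q$ is supported within $|\cdot|_n$-distance $R$ of the $n$-cell $Q$, then
\[
Z_{n+m}^V\Bigl(\sum_Q\theta_Q\Bigr)\le C_RJ_n(V)^{1-q}\sum_QZ_m^{V_n}(M^n\theta_Q).
\]
\item Let $Y$ be measurable with respect to a $\sigma$-algebra $\mathcal F$, and let $\dist(U,V_n)\le R$. If the conditional laws of $U$ given $\mathcal F$ satisfy $Z_m^{V_n}\le a$, then $Z_{n+m}^V(Y+M^{-n}U)\le C_R\,a\,Z_n^V(Y)$.
\item Let $\ell_v$ be the uniform probability on the segment $[0,v]$. If $\dist(v,V)\ge1$, then $Z_m^V(\ell_v*\theta)\le2^qZ_m^{V+\R v}(\theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), cover a ball of radius $1+R$ by unit balls, and note that each grid cube lies in the unit ball about any of its points. In (ii), at most $C_R$ of the functions $x\mapsto\theta_Q\{|\Lambda_{n+m}y-x|\le1\}$ are nonzero at any point, and $Z_{n+m}^V(\theta_Q)=J_n(V)^{1-q}Z_m^{V_n}(M^n\theta_Q)$. For (iii), split according to the cell containing $Y$. Convexity gives $Z_m^{V_n}(M^n\theta_Q)\le a\Pr(Y\in Q)^q$, and we apply (ii) and (i).

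For (iv), put $V'=V+\R v$. Write $x=(x',s)$, with $x'\in(M^mV')^\perp$ and $s$ the coordinate along $\Lambda_mv$. Let $f(x',s)$ and $g(x')$ be the functions whose $q$th powers are integrated on the two sides. Then
\[
f(x',s)\le\frac{2g(x')}{|v|_m},\qquad\int f(x',s)\,ds\le2g(x').
\]
Hence $\int f^q\le2^q|v|_m^{1-q}\int g^q$. Finally, $|v|_m=|v|_0J_m(V')/J_m(V)$.
\end{proof}

By (i) and (iii),
\begin{equation}\label{eq:submult}
Z_{n+m}^V(\nu)\le CZ_n^V(\nu)Z_m^{V_n}(\nu).
\end{equation}
So the limits $\alpha(j)=\lim_nn^{-1}\log\sup_{\dim V=j}Z_n^V(\nu)$ exist, and $\alpha(d)=(1-q)\log|\det M|$. We shall prove
\begin{equation}\label{eq:goal}
\alpha(0)\le\alpha_*:=\max\Bigl\{\alpha(d),\ \log\sum p^q\Bigr\}.
\end{equation}
Suppose not. Then there is $d_*<d$ with
\begin{equation}\label{eq:gap}
\alpha:=\alpha(d_*)>\alpha_*\ge\alpha(d_*+1).
\end{equation}
We assume \eqref{eq:gap} until we reach a contradiction. From now on $\dim V=d_*$, and the next two lemmas are uniform in $V$.

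\subsection{Flattening}

\begin{lemma}\label{lem:block}
Given $R\ge1$, there is $\eps_1>0$ such that the following holds for all large $m$, with $r=\lceil\varrho^{-m/2}\rceil$. Let $1\le|v_l|_m\le R$ for $1\le l\le2r$. Let $\theta$ be the law of $\sum_l\xi_lv_l$, where the $\xi_l$ are independent and uniform on $\{0,1\}$. Then $Z_m^V(\theta*\nu)\le\ee^{(\alpha-\eps_1)m}$.
\end{lemma}

\begin{proof}
Put $s=\lfloor r^{1/(d+2)}\rfloor$, which grows exponentially in $m$. By the pigeonhole principle, $s$ of the vectors lie within $|\cdot|_m$-distance $1/s$ of one of them, say $v$. Condition on the other $\xi_l$. By convexity and Lemma~\ref{lem:Z}(i), at the cost of a constant factor we may replace $\theta$ by the law of $\Xi v$, where $\Xi$ is a binomial $(s,1/2)$ variable plus an independent uniform variable on $[0,1]$.

The density of $\Xi$ is unimodal and at most $Cs^{-1/2}$. It therefore changes by at most $Cs^{-1/4}$ in $L^1$ when convolved with the uniform law on $[0,s^{1/4}]$. With $y=s^{1/4}v$, we obtain
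\[
Z_m^V(\theta*\nu)^{1/q}\le CZ_m^V(\ell_y*\nu)^{1/q}+Cs^{-1/4}Z_m^V(\nu)^{1/q}.
\]
The second term has the required exponential gain.

For the first, note that $|y|_0\le s^{1/4}R\varrho^m<1$ and $|y|_m\ge s^{1/4}$. Let $j$ be the first index with $|y|_j\ge1$. Then $|y|_j\le\|M\|$, so $s^{1/4}\le\|M\|^{m-j+1}$ and $m-j\ge cm$. Parts (iii) and (iv) of Lemma~\ref{lem:Z} give
\[
Z_m^V(\ell_y*\nu)\le CZ_j^V(\nu)\,Z_{m-j}^{V_j+\R M^jy}(\nu)
\le\ee^{\alpha j+\alpha_*(m-j)+o(m)}.
\]
Since $\alpha_*<\alpha$, this finishes the proof.
\end{proof}

\begin{lemma}\label{lem:flat}
For each $\sigma>0$ there is $\eps>0$ such that the following holds for large $n$. Let $\theta$ be a finitely supported positive measure of mass at most one, with atoms of mass at most $\ee^{-\sigma n}$. If $|y-y'|_0\le1\le|y-y'|_n$ for all distinct atoms $y,y'$, then $Z_n^V(\theta*\nu)\le\ee^{(\alpha-\eps)n}$.
\end{lemma}

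\begin{proof}
\emph{Step 1: binary trees.} We claim that there are $R,c_1>0$, depending on $\sigma$, with the following property. For each fixed $m$ and large $n$, every set of at least $\ee^{\sigma n/2}$ atoms contains points $y_a$, $a\in\{0,1\}^h$, with $h\ge c_1n/m$, such that
\begin{equation}\label{eq:tree}
1\le|y_a-y_b|_{j_i}\le R\quad\text{whenever $a$ and $b$ first differ in place $i$}.
\end{equation}
Here $j_1\ge m$, $j_{i+1}\ge j_i+m$ and $j_h\le n$.

Choose $m_0$ with $2^{(d+1)/m_0}\le\ee^{\sigma/8}$. For $0\le i\le n/m_0$, let $z_i(y)$ be the vector of integer parts of $\Lambda_{im_0}y$ in orthonormal coordinates. Pass to a subset on which $z_0$ is constant, each $z_i$ is constant modulo $2$, and the sequence $(z_i(y))_i$ determines $y$. This costs a factor of at most $C2^{dn/m_0}$. The sequences form a tree whose degrees are bounded in terms of $m_0$. If two of them first differ at $i$, the corresponding points are at $|\cdot|_{im_0}$-distance between $1$ and $R=\sqrt d\,\|M\|^{m_0}$.

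Now work from the leaves to the root. At each level, keep either the vertices with one child or those with several, whichever carry more leaves. At least $\ee^{\sigma n/4}$ leaves remain. Hence there are at least $cn$ levels at which every vertex branches. Select every $m$th such level, keep two children at the selected levels, and keep one elsewhere. This proves the claim.

Subtract from $\theta$ the largest possible multiple of the uniform probability $\tau$ on such a set $\{y_a\}$. This removes an atom. Repeat until fewer than $\ee^{\sigma n/2}$ atoms remain; their total mass is at most $\ee^{-\sigma n/2}$. By convexity, it suffices to prove the estimate for the measures $\tau$, with one fixed $m$.

\emph{Step 2: a convolution power.} Take $\eps_1$ and $r$ from Lemma~\ref{lem:block}, with $m$ so large that $2rR\varrho^m\le1$. Let $a^1,\dots,a^{2r}$ be independent and uniform in $\{0,1\}^h$. Let $\psi$ be the law of $Y=\sum_l(-1)^ly_{a^l}$, and put $\zeta_j=Z_j^V(\psi*\nu)$.

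Let $Y_i$ be the same sum with all bits after the $i$th replaced by zero. Then $Y_h=Y$, and \eqref{eq:tree} gives $|Y-Y_i|_j\le1$ for $j\le j_{i+1}-m$. Given the first $i-1$ bits of all the $a^l$, the increment $Y_i-Y_{i-1}$ has the form $\sum_l\xi_lv_l$ with $1\le|v_l|_{j_i}\le R$. Apply Lemma~\ref{lem:Z}(iii) at level $j=j_i-m$, splitting $\nu=\nu_j*M^{-j}\nu$, and use Lemma~\ref{lem:block} for $V_j$. With Lemma~\ref{lem:Z}(i), this gives
\[
\zeta_{j_i}\le C\ee^{(\alpha-\eps_1)m}\zeta_{j_i-m}.
\]
Put $\eps_2=c_1\eps_1/4$. Lemma~\ref{lem:Z}(iii) also gives, for all $j,k\ge0$,
\[
\zeta_{j+k}\le C\zeta_jZ_k^{V_j}(\nu)\le C'\ee^{(\alpha+\eps_2)k}\zeta_j.
\]
The constants $C,C'$ do not depend on $m$, and $\zeta_0$ is bounded. Fix $m$ so large that also $CC'\le\ee^{\eps_1m/2}$. Use the first inequality on the $h$ intervals $[j_i-m,j_i]$ and the second on the remaining intervals. Since $mh\ge c_1n$, we get $\zeta_n\le C''\ee^{(\alpha-\eps_2)n}$.

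\emph{Step 3: back to $\tau$.} Let $f\ge0$ be an $L^q$ function on a Euclidean space, let $\tau$ be a probability, and let $\psi$ be the probability with $\widehat\psi=|\widehat\tau|^{2r}$. We claim that
\begin{equation}\label{eq:amplify}
\|\tau*f\|_q^q\le\|\psi*f\|_q^{1/r}\,\|f\|_q^{q-1/r}.
\end{equation}
Normalize $\|f\|_q=1$ and put $g=f^{q/2}$. Jensen's inequality, first for $\tau$ and then for the probability $|\widehat g|^2d\lambda$, gives
\[
\|\tau*f\|_q^q\le\|\tau*g\|_2^2\le\Bigl(\int|\widehat\tau|^{2r}|\widehat g|^2\Bigr)^{1/r}=\langle\psi*g,g\rangle^{1/r}.
\]
We have $2g(x)g(y)\le f(x)f(y)^{q-1}+f(y)f(x)^{q-1}$, and $\psi$ is symmetric. Hence $\langle\psi*g,g\rangle\le\langle\psi*f,f^{q-1}\rangle\le\|\psi*f\|_q$, which proves \eqref{eq:amplify}.

Applying this in $V_n^\perp$, we conclude that
\[
Z_n^V(\tau*\nu)\le\zeta_n^{1/(qr)}Z_n^V(\nu)^{1-1/(qr)}\le\ee^{(\alpha-\eps_2/(qr))n+o(n)}.\qedhere
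\]
\end{proof}

\subsection{An extremal subspace}

\begin{lemma}\label{lem:V}
There are $V$ of dimension $d_*$ and $c>0$ such that $n^{-1}\log Z_n^V(\nu)\to\alpha$, and $\dist(t_u-t_v,V)\ge c^k$ for all large $k$ and all distinct $u,v\in\Sigma^k$.
\end{lemma}

\begin{proof}
We first use a standard maximizing-measure argument; compare \cite{Schreiber}. By \eqref{eq:submult}, the continuous functions $\varphi_n(V)=\log(CZ_n^V(\nu))$ on the Grassmannian are subadditive over $V\mapsto MV$. Consequently,
\[
\varphi_n(V)\le\frac1k\sum_{j<n}\varphi_k(M^jV)+O_k(1).
\]
Let $V^{(n)}$ maximize $\varphi_n$, and let $\mathfrak m$ be a limit point of the measures $n^{-1}\sum_{j<n}\delta_{M^jV^{(n)}}$. Then $\mathfrak m$ is invariant and $\int\varphi_k\,d\mathfrak m\ge k\alpha$ for all $k$. Since $\limsup\varphi_n/n\le\alpha$ everywhere, Kingman's theorem gives $\varphi_n/n\to\alpha$ $\mathfrak m$-almost everywhere.

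Call $V$ split if $V=\bigoplus_i(V\cap E_i)$. Write $M=O\Delta$, where $\Delta=|\beta_i|$ on $E_i$ and $O$ is orthogonal and preserves each $E_i$. In Pl\"ucker coordinates $\Delta$ is positive and diagonal, so $\Delta^nV$ converges to a $\Delta$-invariant subspace. This limit is split because the $|\beta_i|$ are distinct. Hence $M^nV$ approaches the closed set of split subspaces, and $\mathfrak m$ is carried by that set.

A split $V\ne\R^d$ has $V\cap E_i\ne E_i$ for some $i$, and $\dist(y,V)\ge\dist(\pi_iy,V\cap E_i)$. If $V\cap E_i=\{0\}$, the separation follows from \eqref{eq:expsep}. Consider the invariant set of split $V$ for which $V\cap E_i$ is a line in a plane $E_i$. The distribution of this line is invariant under an irrational rotation, hence uniform. For fixed $y\in E_i$, the event $\dist(y,V\cap E_i)<\eps|y|$ thus has measure at most $\eps$. Take $\eps=(2(\#\Sigma)^2)^{-k}$ and $y=\pi_i(t_u-t_v)$. The Borel--Cantelli lemma and \eqref{eq:expsep} show that $\mathfrak m$-almost every $V$ has both properties.
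\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Take $V$ from Lemma~\ref{lem:V}. Choose an integer $\kappa\ge1$ such that, with $n=\kappa k$ and $k$ large, $|t_u-t_v|_{k+n}\ge1$ for distinct $u,v\in\Sigma^k$. Choose $\sigma>0$ with $q\kappa\sigma<\alpha-\alpha_*$.

Call an atom of $\nu_k$ in a $k$-cell $Q$ heavy if its mass exceeds $\ee^{-\sigma n}\nu_k(Q)$. The other atoms in $Q$, mapped by $M^k$ and with masses divided by $\nu_k(Q)$, satisfy the hypotheses of Lemma~\ref{lem:flat} for $V_k$. Each cell has at most $\ee^{\sigma n}$ heavy atoms. So the sum over cells of the $q$th powers of their heavy masses is at most $\ee^{q\sigma n}(\sum p^q)^k$. Parts (i) and (ii) of Lemma~\ref{lem:Z} now give
\[
Z_{k+n}^V(\nu)\le CZ_k^V(\nu)\,\ee^{(\alpha-\eps)n}+C\ee^{q\sigma n+\alpha_*k}Z_n^{V_k}(\nu).
\]
Both terms are exponentially smaller than $\ee^{\alpha(k+n)}$. This contradicts Lemma~\ref{lem:V} and proves \eqref{eq:goal}.

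By Lemma~\ref{lem:Z}(i), the supremum in the theorem is at most
\[
C_R\Bigl(\sum w\Bigr)^kZ_k^{\{0\}}(\nu)^{1/q}\le\Bigl(\ee^{\alpha_*/q}\sum w\Bigr)^k\ee^{o(k)}\le|\det M|^{k/q}\ee^{o(k)}.
\]
The last step uses $\sum w^q\le\sum w\le|\det M|$. Since $q$ is arbitrary, the theorem follows.
\end{proof}

\section{Frames for typical matrices}\label{sec:main}

For separated systems, suitably normalized Lebesgue measure on large balls gives an averaging sequence, in the spirit of Strichartz's mean-square asymptotics \cite{Strichartz}. With overlaps, the Bessel bound can fail on functions concentrated where many pieces meet. We insert a sparse Riesz product that damps these functions.

\subsection{A smoothing operator}

Let $M$ be typical, with $N<|\det M|$. Choose $L$ with $(1+LN^2)N^L<|\det M|^L$, and put
\[
B=M^L,\qquad\mathscr S=\{M^l(d_i-d_j):0\le l<L,\ i\ne j\},\qquad\Sigma=\D_L\cup(\D_L+\mathscr S).
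\]
Then $\#\Sigma<|\det B|$. In this section $t_z$ and $b_z$ are formed with $B$. The matrix $B$ satisfies (T1), so by Lemma~\ref{lem:sep}(i), Theorem~\ref{thm:count} applies to $B$ and any finite subset of $G_L$.

Extend functions on $\D_L$ by zero. Define $\Phi:\ell^2(\D_L)\to\ell^2(\mathscr S\times\Sigma)$ by
\[
\Phi f(s,z)=a\bigl(f(z)+f(z-s)\bigr),\qquad 2a^2\bigl(\#\mathscr S+L(N-1)\bigr)=1,\quad a>0.
\]
Since the sum defining $G_L$ is direct, two points of $\D_L$ differ by an element of $\mathscr S$ exactly when their words differ in one place. Therefore $\Phi^*\Phi=2a^2(\#\mathscr S\cdot I+\mathrm{Adj})$, where $\mathrm{Adj}$ is the adjacency matrix of a connected graph that is regular of degree $L(N-1)$. It follows that $\Phi^*\Phi$ fixes the constants and has norm $\kappa<1$ on their orthogonal complement. In particular, $\|\Phi\|=1$.

Fix $R>0$. For $g\in G_\infty$ and $z\in\Sigma^k$, put
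\[
n_k^g(z)=\#\{z'\in\Sigma^k:|B^kg+b_z-b_{z'}|\le R\}.
\]

\begin{lemma}\label{lem:damp}
For each $g\in G_\infty\setminus\{0\}$ there are $C,\eps>0$ such that
\begin{equation}\label{eq:damp}
\sum_{s\in\mathscr S^k,\ z\in\Sigma^k}n_k^g(z)\,|\Phi^{\otimes k}F(s,z)|^2\le C\ee^{-\eps k}\|F\|^2
\end{equation}
for all $k\ge0$ and $F\in\ell^2(\D_L^k)$. For $g=0$, the left side is at most $C\|F\|^2$.
\end{lemma}

\begin{proof}
Let $\varpi=N^{-L}(\Phi1)^2$. This is a probability on $\mathscr S\times\Sigma$ whose second marginal has full support. Let $g\ne0$. Theorem~\ref{thm:count}, with $w=1$ on $\Sigma$, gives $\max n_k^g\le\ee^{o(k)}$.

For $\eta\in\Sigma-\Sigma$, put $w(\eta)=\varpi\{(s,z):z-\eta\in\Sigma\}$. Then $\sum w=\#\Sigma<|\det B|$. Also $w(\eta)<1$ for $\eta\ne0$, since a finite set contains no nonzero translate of itself. We may thus multiply all $w(\eta)$, $\eta\ne0$, by a fixed $\vartheta>1$ and still apply Theorem~\ref{thm:count}. Together with Lemma~\ref{lem:sep}(ii), this yields
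\begin{equation}\label{eq:rare}
\varpi^{\otimes k}(n_k^g>0)\le\sum_{|B^kg+b_\eta|\le R}w(\eta_1)\cdots w(\eta_k)\le\vartheta^{-\delta k}\ee^{o(k)}.
\end{equation}

Next we use hypercontractivity, as in Ahlswede and G\'acs \cite{AG}; here is the short argument. Give $\D_L$ its uniform probability, and put $\Psi f=\Phi f/\Phi1$ on the support of $\varpi$. Suppose that $f=1+u\ge0$, where $u$ has mean zero. Then $0\le\Psi f\le N^L$, $\int\Psi u\,d\varpi=0$, and $\|\Psi u\|_2^2\le\kappa\|u\|_2^2$. Choose $r>2$ with $(r-1)N^{L(r-2)}\kappa\le1$. Taylor's formula gives
\[
\|\Psi f\|_r^r\le1+\tfrac12r(r-1)N^{L(r-2)}\kappa\|u\|_2^2\le1+\tfrac r2\|u\|_2^2\le\|f\|_2^r.
\]
Since $|\Psi f|\le\Psi|f|$, the map $\Psi$ is a contraction from $L^2$ to $L^r(\varpi)$. By Minkowski's integral inequality, so is $\Psi^{\otimes k}$. With $f=N^{Lk/2}F$, H\"older's inequality shows that the left side of \eqref{eq:damp} is
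\[
\int n_k^g\,|\Psi^{\otimes k}f|^2\,d\varpi^{\otimes k}\le(\max n_k^g)\,\varpi^{\otimes k}(n_k^g>0)^{1-2/r}\|F\|^2.
\]
Now \eqref{eq:damp} follows from \eqref{eq:rare}.

For $g=0$, sort $z'\ne z$ by the first place where they differ. This gives
\[
n_k^0(z)\le1+\sum_{j=1}^k\ \sum_{g'\in(\Sigma-\Sigma)\setminus\{0\}}n_{k-j}^{g'}(z_{j+1},\dots,z_k).
\]
Use \eqref{eq:damp} in the last $k-j$ variables and $\|\Phi\|=1$ in the first $j$. Summing the geometric series completes the proof.
\end{proof}

\subsection{The Riesz product}

\begin{proposition}\label{prop:avg}
If $M$ is typical and $N<|\det M|$, then an averaging sequence exists.
\end{proposition}

\begin{proof}
Choose a smooth compactly supported $\phi\ge0$ with $\widehat\phi\ge0$ and $\phi\ge1$ on $K-K$. Put $\phi_k(x)=\phi(B^kx)$ and
\[
p_s(\lambda)=a^k\prod_{j=1}^k\bigl(1+e_{-\lambda}(B^{-j}s_j)\bigr),\qquad
d\gamma_k=N^{Lk}\sum_{s\in\mathscr S^k}|p_s(\lambda)|^2\,\widehat{\phi_k}(\lambda)\,d\lambda.
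\]
Identify $\D_L^k$ with the words of length $Lk$. For $f\in\HH$, let $F(u)=N^{-Lk/2}\E(|f|\mid\omega|_{Lk}=u)$, so that $\|F\|\le\|f\|$.

The function $p_s(\lambda)\langle f,e_\lambda(X)\rangle$ is the Fourier transform of a complex measure $\theta_s$. Expand $p_s$ and split $f$ according to its first $Lk$ symbols. This gives $\theta_s=\sum_{z\in\Sigma^k}\theta_{s,z}$, where $\theta_{s,z}$ is supported on $t_z+B^{-k}K$ and has total variation at most $N^{-Lk/2}\Phi^{\otimes k}F(s,z)$. Use primes for the objects attached to a second function $f'$. By Fourier inversion,
\[
\langle\A_k(g)f,f'\rangle=N^{Lk}\sum_{s,z,z'}\iint\phi_k(g+x'-x)\,d\theta_{s,z}(x)\,d\overline{\theta'_{s,z'}}(x').
\]
A term vanishes unless $|B^kg+b_{z'}-b_z|\le R$, where $R$ depends only on $\phi$ and $K$. The Cauchy--Schwarz inequality gives
\[
|\langle\A_k(g)f,f'\rangle|^2\le\|\phi\|_\infty^2\Bigl(\sum_{s,z}n_k^{-g}|\Phi^{\otimes k}F|^2\Bigr)\Bigl(\sum_{s,z}n_k^{g}|\Phi^{\otimes k}F'|^2\Bigr).
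\]
By Lemma~\ref{lem:damp}, $\|\A_k(0)\|$ is bounded, and $\|\A_k(g)\|\to0$ for $g\in G_\infty\setminus\{0\}$.

For $f=f'=1$, the measures $\theta_{s,z}$ are positive and the bound on their mass is an equality. The terms with $z=z'$ then give $\langle\A_k(0)1,1\rangle\ge\|\Phi^{\otimes k}F\|^2=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Exclude the matrices that are not typical and those with $|\det M|=N$. By Lemma~\ref{lem:typical}, this set has the stated size. The implication (i)$\Rightarrow$(ii) is immediate, (ii)$\Rightarrow$(iii) is Theorem~\ref{thm:necessary}, and (iii)$\Rightarrow$(iv) follows from \eqref{eq:WT}.

Assume (iv). Choose characters $\chi_1,\dots,\chi_{N-1}$ whose restrictions form a basis of the mean-zero functions on $\D$. Then $T=\sum_iP[v_{\chi_i}]$ lies between two positive multiples of $I_1-\Pi_1$.

Each of $T$, $\Pi_1=P[1]$ and $I_1=N\int P[v_\chi]\,d\chi$ is an integral of $P[v_\chi]$ against a positive measure on $\widehat G$. By Lemma~\ref{lem:sep}(i), $\widehat{G_l}=(\widehat G)^l$. Taking product measures, we see that $I_n\otimes T$ satisfies the hypothesis of Lemma~\ref{lem:avg}. By Proposition~\ref{prop:avg}, the finite-rank operator $I_n\otimes T\otimes P_0$ belongs to $\W$ for every $n\ge0$. The martingale decomposition
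\begin{equation}\label{eq:mart}
I=P_0+\sum_{n\ge0}I_n\otimes(I_1-\Pi_1)\otimes P_0
\end{equation}
shows that these operators, together with $P_0$, satisfy the hypothesis of Lemma~\ref{lem:cone}. This proves (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ae}]
For almost every $\D$, the differences $d_k-d_0$ are rationally independent, so $\D$ is zero-determined. For these digits $G\cong\Z^{N-1}$, and typicality is a Borel condition on $(M,\D)$. The result follows from Fubini's theorem and the preceding proof.
\end{proof}

\section{Explicit ratios, critical measures and an example}\label{sec:examples}

\subsection{Consecutive digits}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Put $\beta=1/\rho$. By Gauss's lemma, a nonzero integer Laurent polynomial vanishing at $\beta$ has highest and lowest coefficients of modulus at least $N$. This has two consequences:
\begin{enumerate}
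\item[(a)] No $g\in G_\infty\setminus\{0\}$ has the form $t_u-t_v$ with $u,v\in D_N^n$.
\item[(b)] For $u,v\in D_N^{n+m}$, we have $b_u-b_v\in G_m$ exactly when $u$ and $v$ agree in their first $n$ places.
\end{enumerate}
The convex hull of $K$ is $[0,\ell]$, where $\ell=(N-1)/(\beta-1)<1$. The gaps of $K$ have length at most $\rho(1-\ell)$, and the points $b_u$, $u\in D_N^n$, are $1$-separated.

We first show that $\mu(K+g)=0$ for $g\in G_\infty\setminus\{0\}$. Otherwise, L\'evy's zero--one law gives sequences $\omega,\omega'$ with $X(\omega)=X(\omega')+g$ and $\mu(F_n)\to1$, where
\[
F_n=K\cap\beta^n(K+g-t_{\omega|_n}).
\]
Thus $F_n\to K$ in the Hausdorff metric, and eventually all gaps of $F_n$ are shorter than $1-\ell$. But $\beta^n(K+g-t_{\omega|_n})$ is a union of translates of $K$ whose convex hulls are at least $1-\ell$ apart. So $F_n$ lies in the single translate containing $X_n(\omega)$, namely $K+g_n$ with $g_n=\beta^n(g+t_{\omega'|_n}-t_{\omega|_n})$. Comparing endpoints gives $g_n\to0$. Since $g_{n+1}-\beta g_n\in\Z$, eventually $g_{n+1}=\beta g_n$, and hence $g_n=0$. This contradicts (a).

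Take $\phi$ as in Proposition~\ref{prop:avg}, and put $\phi_k(x)=\phi(\beta^kx)$ and $d\gamma_k=N^k\widehat{\phi_k}\,d\lambda$. Here $\HH=L^2(\mu)$, and $\A_k(g)$ has the nonnegative kernel $N^k\phi_k(g+x-y)$. Intervals of length $\rho^k$ have mass $O(N^{-k})$, so Schur's test bounds these operators uniformly. Moreover, $\langle\A_k(0)1,1\rangle\ge1$, while for $g\in G_\infty\setminus\{0\}$,
\[
\langle\A_k(g)1,1\rangle\le C\mu\{y:\dist(y,K+g)\le C\rho^k\}\longrightarrow0.
\]
As the kernel is nonnegative and bounded functions are dense, $\A_k(g)\to0$ weakly. Thus $(\gamma_k)$ is an averaging sequence.

By (b), the average of $P[v_\chi]$ over the annihilator of $G_m$ in $\widehat{G_{n+m}}$ is $N^{-n}I_n\otimes\Pi_m$. Lemma~\ref{lem:avg} gives $I_n\otimes P_0\in\W$. Conjugation by multiplication by an exponential preserves $\W$. Hence $I_n\otimes P_\lambda\in\W$ for all $n\ge0$ and $\lambda\in\R$.

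For $1\le r<N$, extend $\ee^{-2\pi irx/N}$ from $[0,\ell]$ to a smooth $1$-periodic function. Its Fourier series gives rapidly decreasing coefficients $a_\xi$ with $\sum_{\xi\in r/N+\Z}a_\xi e_\xi=1$ on $K$. Put $h_\xi=e_{\beta\xi}(X)=\ee^{2\pi ir\omega_1/N}e_\xi(X_1)$. Then $h_\xi$ has mean zero, and $\sum_{\xi\in r/N+\Z}a_\xi h_\xi=\ee^{2\pi ir\omega_1/N}$. Let
\[
T=\sum_{r=1}^{N-1}\sum_{\xi\in r/N+\Z}|a_\xi|\,P[h_\xi].
\]
Each $I_n\otimes T$ is a compact element of $\W$. The Cauchy--Schwarz inequality gives $T\ge c(I_1-\Pi_1)\otimes P_0$. By \eqref{eq:mart}, $P_0+\sum_nI_n\otimes T$ is bounded below by a positive multiple of $I$.

For the upper bound, let $\Delta_j$ be the projection onto the $j$th martingale difference. For $h$ of mean zero, put $s_j=\|\Delta_jh\|$. Then $P[h]\le(\sum_js_j)\sum_js_j\Delta_j$. Since $I_n\otimes\Delta_j=\Delta_{n+j}$, it follows that $\sum_nI_n\otimes P[h]\le(\sum_js_j)^2I$. For $h=h_\xi$ we have $s_j\le C|\xi|\rho^j$. Therefore $\sum_nI_n\otimes T\le C(\sum|a_\xi||\xi|^2)I$, and Lemma~\ref{lem:cone} gives a Fourier frame.

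Finally, let $N=2$ and $\rho=b/a$ in lowest terms. If $\rho>1/2$, there is no frame by \eqref{eq:WT}. If $\rho<1/2$ and $b\ge2$, the first assertion applies. If $b=1$, the measure is spectral for even $a$ \cite{JP} and has no frame for odd $a$ \cite{PLT,FSW}.
\end{proof}

\subsection{The critical case}

We use two facts about $M=N$ on the line, with $0\in\D$. If $\D\subset\Z$ is a complete residue system modulo $N$ with greatest common divisor one, then $K$ tiles $\R$ by $\Z$ \cite{GH}. In that case $\mu$ is Lebesgue measure on $K$ and $H=0$ \cite[Theorem~1.3]{WT2}, so $\{e_{l+t}(X)\}_{l\in\Z}$ is an orthonormal basis of $\HH$ for every $t$. Secondly, if $\D\subset\R$ and $K$ has positive Lebesgue measure, then a nonzero multiple of $\D$ lies in $\Z$ \cite{LW}.

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
By the second fact, $\mu$ is singular outside a meagre set of digits. The space $\HH$ does not depend on the digits, and the functions $w_n=\exp(2\pi in\sum_j\omega_jN^{-j})$, $n\in\Z$, form an orthonormal basis of it.

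Fix $n$ and a weak* open neighborhood $\mathcal U$ of $P[w_n]$. Let $\mathcal O$ be the set of digit vectors for which $\mathcal C\cap\mathcal U$ contains an operator of norm less than $2$. It is open, because each $P_\lambda$ is norm continuous in the digits. We show that it is dense.

Take integer digits with $p_0=0$, $p_i\equiv i\pmod{N^J}$ and greatest common divisor one. Put $v=\exp(2\pi in\sum_{j\le J}\omega_jN^{-j})$. Then $e_{n+N^Jl}(X)=v\cdot e_{l+nN^{-J}}(X_J)$ for $l\in\Z$. By the first fact,
\[
\sum_{l\in\Z}P_{n+N^Jl}=P[v]\otimes I=v\,(\Pi_J\otimes I)\,\overline v,
\]
with strong convergence. The right side is a projection, does not depend on the $p_i$, and tends strongly to $P[w_n]$ as $J\to\infty$. So, for one fixed large $J$, all these digit vectors lie in $\mathcal O$. Their nonzero real multiples do too, since scaling the digits does not change $\mathcal C$.

These multiples are dense. Indeed, given digits with $d_1\ne0$, take a large prime $p_1\equiv1\pmod{N^J}$. Choose $p_i\equiv i\pmod{N^J}$ within $2N^J$ of $p_1d_i/d_1$, with $p_1\nmid p_2$. Then $d_1p_i/p_1\to d_i$ as $p_1\to\infty$.

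The weak* topology is metrizable on bounded sets. By Baire's theorem, for a residual set of digits, $P[w_n]\in\W$ for all $n$. Since $\sum_nP[w_n]=I$, Lemma~\ref{lem:cone} applies.
\end{proof}

\subsection{The exceptional set}

\begin{example}\label{ex:unit}
Let $M=\beta=(3+\sqrt5)/2$ and $\D=\{0,1\}$. We show that all the conclusions of Theorem~\ref{thm:necessary} hold, but that there is no frame measure.

Since $\beta>2$, the two pieces are disjoint and $H=0$. Identify $\Z[\beta]$ with $\Z^2$. The powers $\beta^j$ become primitive, pairwise nonparallel vectors $v_j$, and the character sum of $\D_n$ is $\prod_{j<n}(1+z^{v_j})$ on the two-torus. A Laurent polynomial vanishing on its zero set is divisible by each of these distinct irreducible factors, hence by their product. If its exponents lie in $\D_n$, comparison of Newton polygons shows that the quotient is constant. Thus every $\D_n$ is zero-determined.

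Suppose that $\Gamma$ satisfies \eqref{eq:frame}. Translate the digits to $\pm1/2$, let $r_j=\pm1$ be the sign of the $j$th digit, and put $\xi_j=\pi\beta^{-j}\lambda$. Write $\widehat f(\lambda)=\langle f,e_\lambda\rangle$. Then $\widehat1=\prod_j\cos\xi_j$, and multiplication by $r_j$ replaces $\cos\xi_j$ by $-i\sin\xi_j$.

The integers $l_j=\beta^j+\beta^{-j}$ are odd when $3\nmid j$, and $\xi_{n-j}+\xi_{n+j}=l_j\xi_n$. Take a finite set $J\subset\N$ of such indices and $n>\max J$. Put $W=\{n\}\cup(n-J)\cup(n+J)$ and
\[
f=\frac{r_n}{\#J}\sum_{j\in J}(1+r_{n-j}r_{n+j}).
\]
The factor $1+r_{n-j}r_{n+j}$ contributes $\cos(l_j\xi_n)$, whose modulus is at most $l_j|\cos\xi_n|$. Hence $|\widehat f|\le(\max_Jl_j)|\cos\xi_n|\prod_{j\notin W}|\cos\xi_j|$.

Let $U=\{\lambda:|\cos\xi_n|<\eps\}$. By \eqref{eq:window} and $\|f-r_n\|^2=1/\#J$,
\[
\int_U|\widehat{r_n}|^2\,d\Gamma\le C_J\eps^2+\frac{2C}{\#J}.
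\]
Off $U$ we have $|\widehat{r_n}|\le\eps^{-1}|\sin\xi_n|\,|\widehat1|$, which tends to zero in $L^2(\Gamma)$ as $n\to\infty$. Thus $A\le C_J\eps^2+2C/\#J$. Letting $\eps\to0$ and then $\#J\to\infty$ gives a contradiction.
\end{example}

A criterion valid for every pair $(M,\D)$ must therefore involve more arithmetic than Theorem~\ref{thm:necessary} does, and we do not obtain one. For two digits on the line, the ratios $\rho<1/2$ not covered by Theorem~\ref{thm:explicit} are those for which $\rho$ or $1/\rho$ is an algebraic integer.

\begin{thebibliography}{99}

\bibitem{AG}
R. Ahlswede and P. G\'acs, Spreading of sets in product spaces and hypercontraction of the Markov operator, \emph{Ann. Probab.} \textbf{4} (1976), 925--939.

\bibitem{CS}
E. Corso and P. Shmerkin, Dynamical self-similarity, $L^q$-dimensions and Furstenberg slicing in $\R^d$, arXiv:2409.04608, 2024.

\bibitem{DHL}
X.-R. Dai, X.-G. He and K.-S. Lau, On spectral $N$-Bernoulli measures, \emph{Adv. Math.} \textbf{259} (2014), 511--531.

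\bibitem{PLT}
J. de Dios Pont, L. Liehr and M. A. Taylor, Cantor measures with odd base do not admit Fourier frames, arXiv:2607.08656, 2026.

\bibitem{DHW}
D. E. Dutkay, D. Han and E. Weber, Continuous and discrete Fourier frames for fractal measures, \emph{Trans. Amer. Math. Soc.} \textbf{366} (2014), 1213--1235.

\bibitem{DHLai}
D. E. Dutkay, J. Haussermann and C.-K. Lai, Hadamard triples generate self-affine spectral measures, \emph{Trans. Amer. Math. Soc.} \textbf{371} (2019), 1439--1481.

\bibitem{FS}
D. Freeman and D. Speegle, The discretization problem for continuous frames, \emph{Adv. Math.} \textbf{345} (2019), 784--813.

\bibitem{FSW}
X.-Y. Fu, Z.-J. Song and W.-J. Wang, A Walsh-quotient obstruction for Fourier frames on odd reciprocal-power Bernoulli convolutions, arXiv:2607.10547, 2026.

\bibitem{FW}
X.-Y. Fu and W.-J. Wang, Nonexistence of frame measures for separated uniform consecutive-digit Bernoulli convolutions, arXiv:2608.19676, 2026.

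\bibitem{GH}
K. Gr\"ochenig and A. Haas, Self-similar lattice tilings, \emph{J. Fourier Anal. Appl.} \textbf{1} (1994), 131--170.

\bibitem{Hochman}
M. Hochman, On self-similar sets with overlaps and inverse theorems for entropy, \emph{Ann. of Math.} \textbf{180} (2014), 773--822.

\bibitem{JP}
P. E. T. Jorgensen and S. Pedersen, Dense analytic subspaces in fractal $L^2$-spaces, \emph{J. Anal. Math.} \textbf{75} (1998), 185--228.

\bibitem{LW}
J. C. Lagarias and Y. Wang, Tiling the line with translates of one tile, \emph{Invent. Math.} \textbf{124} (1996), 341--365.

\bibitem{LaiWang}
C.-K. Lai and Y. Wang, Non-spectral fractal measures with Fourier frames, \emph{J. Fractal Geom.} \textbf{4} (2017), 305--327.

\bibitem{Rapaport}
A. Rapaport, Dimension of diagonal self-affine sets and measures via non-conformal partitions, arXiv:2309.03985, 2023.

\bibitem{Schreiber}
S. J. Schreiber, On growth rates of subadditive functions for semiflows, \emph{J. Differential Equations} \textbf{148} (1998), 334--350.

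\bibitem{Shmerkin}
P. Shmerkin, On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions, \emph{Ann. of Math.} \textbf{189} (2019), 319--391.

\bibitem{Strichartz}
R. S. Strichartz, Fourier asymptotics of fractal measures, \emph{J. Funct. Anal.} \textbf{89} (1990), 154--187.

\bibitem{Wang}
W.-J. Wang, Frame measure rigidity and fiber entropy for homogeneous self-similar measures, arXiv:2611.14002, 2026.

\bibitem{WT1}
Z. Wang and W. Tang, Entropy and frame measures for self-similar measures, arXiv:2611.09190, 2026.

\bibitem{WT2}
Z. Wang and W. Tang, Entropy and frame measures for self-affine measures, arXiv:2611.20880, 2026.

\end{thebibliography}
\end{document}
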